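\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{geometry}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fkr}{\mathfrak{r}}
\newcommand{\md}{\mathrm{md}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
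\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[Orbifold compactifications of $\bC^n$ and quantum cohomology]{K\"ahler orbifold compactifications of $\bC^n$\\ and quantum cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX$ be a compact complex orbifold and $\cY\subset\cX$ a K\"ahler suborbifold with complement $\bC^n$. We show that $\cX$ is a weighted projective space $\bP(1,w_1,\dots,w_n)$ and that $\cY$ is its hyperplane at infinity. We also show, in every dimension, that an asymptotically conical Ricci-flat K\"ahler metric on $\bC^n$ is flat. Li and Zhou proved the first statement for manifolds and the second for $n\le3$. The new ingredient is the equality case of Shokurov's conjecture on minimal discrepancies for isolated Fano cone singularities. We prove it using orbifold quantum cohomology, the Riemann--Roch theorem and the nonvanishing of $L(1,\chi)$.
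\end{abstract}

\maketitle

\section{Introduction}

This paper answers two rigidity questions about $\bC^n$, $n\ge2$. The first comes from Hirzebruch's problem of classifying the compactifications of $\bC^n$ \cite{Hir54}. Building on Brenton--Morrow \cite{BM78}, Li and Zhou proved that $(\bP^n,\bP^{n-1})$ is the only way to complete $\bC^n$ to a compact complex manifold by adding a K\"ahler submanifold \cite[Theorem 1.1]{LZ24}. Versions for other open manifolds were then obtained in \cite{LP25,Wan26}. Once orbifold points are allowed at infinity there are infinitely many compactifications, namely the weighted projective spaces. We show that there are no others.

\begin{thm}\label{thm-main}
Let $\cX$ be a connected compact complex orbifold and let $\cY\subset\cX$ be a closed suborbifold that admits a K\"ahler metric. Assume that $\cX\setminus\cY$ is isomorphic to the complex manifold $\bC^n$. Then there are positive integers $w_1,\dots,w_n$ and an isomorphism of orbifolds $\cX\cong\bP(1,w_1,\dots,w_n)$ that takes $\cY$ to $\{x_0=0\}=\bP(w_1,\dots,w_n)$.
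\end{thm}

The closest earlier work is that of Gathercole and Simeonov \cite{GS26}, who studied the case of isolated cyclic quotient singularities by means of symplectic cohomology. They showed that $\cX$ is then a Fano rational homology projective space, computed its index and found unirulings of high degree. Their Conjecture D is that case of Theorem \ref{thm-main}. For manifolds, the proof in \cite{LZ24} ends with the Kobayashi--Ochiai theorem \cite{KO73}. This step is missing for orbifolds, because a large Fano index does not single out weighted projective spaces (Example \ref{ex}).

The second question concerns asymptotically conical (AC) Ricci-flat K\"ahler metrics. These are complete metrics that converge at a polynomial rate to a K\"ahler cone with smooth link (Definition \ref{def-AC}).

\begin{conj}[{\cite[Conjecture 1.2]{LZ24}; cf.\ \cite[Remark 5.3]{Tia06}}]\label{conj-AC}
Every AC Ricci-flat K\"ahler metric on $\bC^n$ is flat.
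\end{conj}

Tian proved this for $n=2$ \cite{Tia06}. Li and Zhou proved it for $n=3$ and reduced the general case to a conjecture of Shokurov. If the link may be singular, there are non-flat examples for all $n\ge3$ \cite{Li19,CoR21,Sze19}.

\begin{thm}\label{thm-AC}
The following hold for every $n\ge2$.
\begin{enumerate}
\item The asymptotic cone of an AC K\"ahler metric on $\bC^n$ is biholomorphic to $\bC^n$, with a linear Reeb vector field.
\item Conjecture \ref{conj-AC} is true. In fact, every complete Ricci-flat K\"ahler metric on $\bC^n$ with Euclidean volume growth and quadratic curvature decay is the pull-back of the Euclidean metric by a holomorphic automorphism.
\end{enumerate}
\end{thm}

In both problems, the symplectic argument of \cite{LZ24} shows that the cone at infinity has minimal discrepancy $n-1$, and we use this result as it stands. Shokurov conjectured that the minimal discrepancy of an $n$-dimensional klt singularity is at most $n-1$, with equality only at smooth points. This is known for $n\le3$ \cite{Kaw93,Mar96}. The inequality was proved for isolated Fano cones by Li and Zhou \cite{LZ25} and recently in general by Landi \cite{Lan26}. Both papers leave the equality case open. Our key result settles it for isolated Fano cones (see \S\ref{sec-cones} for the definitions).

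\begin{thm}\label{thm-md}
Let $o\in\cC$ be an isolated Fano cone singularity of dimension $n\ge2$. If $\md(o,\cC)>n-2$, then $\cC$ is equivariantly isomorphic to $\bC^n$ with a linear $\bC^*$-action.
\end{thm}

The bound is optimal, since an ordinary double point has minimal discrepancy $n-2$. Together with McLean's theorem \cite{McL16}, it gives a contact characterization of smoothness. McLean obtained this characterization for all normal isolated singularities of dimension three.

\begin{cor}\label{cor-contact}
A normal isolated quasi-homogeneous singularity of dimension $n\ge2$ whose link is contactomorphic to the standard sphere is smooth. A Sasaki--Einstein manifold that is contactomorphic to the standard sphere $S^{2n-1}$ is round.
\end{cor}

We outline the proof of Theorem \ref{thm-md}. One may assume that $\cC$ is Gorenstein, so that it is the cone over a polarized orbifold $(\cY,\cL)$ with $K_\cY=\cL^{-r}$. Kobayashi and Ochiai determine the Hilbert polynomial from its zeros at $-1,\dots,-(r-1)$. For an orbifold it is a quasi-polynomial, and every twisted sector adds unknown coefficients. We use the orbifold rational curves of \cite{LZ25} to show that $c_1(\cL)$ is invertible in quantum cohomology. This bounds the number of unknowns by $r$ and so determines the Hilbert series. An independence lemma for the numbers $\log(1-\zeta)$, with $\zeta$ a root of unity, identifies it with the Hilbert series of a polynomial ring. The same curves then produce $n$ generators.

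Li and Zhou proposed to reach the equality case through an orbifold version of the Cho--Miyaoka--Shepherd-Barron theorem \cite[Conjecture 2.9]{LZ25}. Our argument bypasses that conjecture and does not prove it. We also leave open whether the K\"ahler hypothesis in Theorem \ref{thm-main} can be dropped, and whether Theorem \ref{thm-md} holds without a $\bC^*$-action.

\section{Preliminaries}

\subsection{Fano cones and AC K\"ahler metrics}\label{sec-cones}

Orbifolds are regarded as smooth Deligne--Mumford stacks, and $X,Y$ denote the coarse spaces of $\cX,\cY$. Cohomology has rational coefficients unless stated otherwise.

By a \emph{cone} we mean $\cC=\Spec R$, where $R=\bigoplus_{k\ge0}R_k$ is a finitely generated normal graded domain of dimension $n\ge2$ with $R_0=\bC$, such that the complement $\cC^\circ$ of the vertex $o$ is smooth. The vertex itself may be smooth. The group $\bC^*$ acts so that $f(t\cdot z)=t^kf(z)$ for $f\in R_k$. The orbifold $\cY=[\cC^\circ/\bC^*]$ carries an ample line bundle $\cL$ with $H^0(\cY,\cL^k)=R_k$, and each stabilizer acts faithfully on the fibre of $\cL$. Conversely, a compact orbifold with a positive line bundle having this faithfulness property is recovered in this way from its section ring \cite{Bai57,Kol04}.

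If $K_\cC$ is $\bQ$-Cartier, the \emph{minimal discrepancy} $\md(o,\cC)$ is the infimum of the discrepancies $a(E,\cC)$ of the prime divisors $E$ over $\cC$ with centre $o$. The number $a(E,\cC)+1$ is the log discrepancy of $E$. We call $o\in\cC$ an \emph{isolated Fano cone singularity} if it is klt, that is, if $\md(o,\cC)>-1$.

A K\"ahler cone is a K\"ahler manifold $(\bR_{>0}\times M,\ g_0=d\fkr^2+\fkr^2g_M,\ J_0)$ whose link $M$ is compact and smooth. With its vertex added it is a normal affine variety. The Reeb vector field $J_0(\fkr\partial_\fkr)$ generates a torus action on it, and a suitable subgroup $\bC^*$ of the complexified torus makes it a cone in the above sense (see \cite[\S2.1]{LZ24}).

\begin{defn}\label{def-AC}
A complete K\"ahler manifold $(W,g,J)$ is \emph{AC with asymptotic cone} $(\cC,g_0,J_0)$ if there are $\epsilon>0$ and a diffeomorphism $\Phi$ from $\{\fkr>1\}$ onto the complement of a compact subset of $W$ such that
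\[
|\nabla^j(\Phi^*g-g_0)|_{g_0}+|\nabla^j(\Phi^*J-J_0)|_{g_0}=O(\fkr^{-\epsilon-j})\qquad\text{for all }j\ge0 .
\]
\end{defn}

\begin{thm}[{Li--Zhou, \cite[Theorem 1.3(1)]{LZ24}}]\label{thm-LZ}
If $\cC$ is the asymptotic cone of an AC K\"ahler metric on $\bC^n$, then $o\in\cC$ is Gorenstein and klt, and $\md(o,\cC)=n-1$.
\end{thm}

The next lemma is a variant of the last step in the proof of \cite[Theorem 1.3]{LZ24}.

\begin{lem}\label{lem-vol}
Let $(\cC,g_0)$ be a K\"ahler cone whose vertex is a smooth point of $\cC$. Then $\cC\cong\bC^n$ with a linear Reeb vector field. If $g_0$ is Ricci-flat, then the link is the unit sphere.
\end{lem}

\begin{proof}
Lift a basis of $\mathfrak m_o/\mathfrak m_o^2$ to eigenfunctions $z_1,\dots,z_n$ of the torus. They generate $R$, and $\fkr\partial_\fkr z_i=\xi_iz_i$ with $\xi_i>0$. Suppose that $g_0$ is Ricci-flat. The logarithm of the ratio of its volume form to the Euclidean one is pluriharmonic on $\bC^n\setminus0$, so it extends across $0$. Its derivative along $\fkr\partial_\fkr$ is the constant $2n-2\sum\xi_i$, and this derivative vanishes at $0$. Hence $\sum\xi_i=n$. By the volume formula of \cite{MSY08} and the AM--GM inequality,
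\[
\mathrm{Vol}(M)/\mathrm{Vol}(S^{2n-1})=(\xi_1\cdots\xi_n)^{-1}\ge1 .
\]
Since $\mathrm{Ric}(g_M)=(2n-2)g_M$, Bishop's theorem shows that $M$ is the unit sphere.
\end{proof}

\subsection{Orbifold compactifications of $\bC^n$}

A suborbifold is given in each uniformizing chart by an invariant complex submanifold. To apply Theorem \ref{thm-LZ} to an arbitrary compactification, we adapt \cite{BM78} and the ansatz of \cite{TY91}.

\begin{prop}\label{prop-compact}
Let $(\cX,\cY)$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item $\cY$ is a connected divisor, $H^1(X)=0$, and each stabilizer acts faithfully on the fibre of $\cO_\cX(\cY)$.
\item The line bundle $\cO_\cX(\cY)$ is positive.
\item Let $\cL=\cO_\cX(\cY)|_\cY$. Then $\bC^n$ has an AC K\"ahler metric with asymptotic cone $\Spec\bigoplus_kH^0(\cY,\cL^k)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The function $|z|^2$ on $\bC^n$ tends to infinity along $\cY$, so $\cY$ has pure codimension one by Hartogs' theorem. If a nontrivial element of a stabilizer acted trivially on the normal line, it would fix points of the chart outside $\cY$. This is impossible because $\cX\setminus\cY$ is a manifold.

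We have $H^k(X,Y)=H^k_c(\bC^n)=0$ for $k\le3$, so $H^k(X)\cong H^k(Y)$ for $k\le2$. In particular $Y$ is connected. The exact sequence $H^{k-2}(Y)\to H^k(X)\to H^k(\bC^n)$ now shows that $H^1(X)=0$ and that $H^2(Y)$ is spanned by $c_1(\cL)$.

(2) A K\"ahler class of $\cY$ is a nonzero real multiple of $c_1(\cL)$. By the $\partial\bar\partial$-lemma, $\cL$ has a metric with positive or with negative curvature. Extend it to $\cO_\cX(\cY)$ and let $s$ be the defining section of $\cY$. After multiplying the metric by $\exp(\mp C\|s\|^2)$ with $C$ large, its curvature is definite on a neighbourhood of $\cY$ in $\cX$. Put $\psi=-\log\|s\|^2$.

If the curvature were negative, $-\psi$ would be plurisubharmonic outside a compact subset of $\bC^n$ and would tend to $-\infty$ at infinity. On a complex line missing that compact set this contradicts the maximum principle. So the curvature is positive, and $\psi$ is strictly plurisubharmonic on $\{\psi\ge c\}$ for some $c$.

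Choose a smooth convex function $\theta$ that is constant on $(-\infty,c]$, has $\theta'>0$ on $(c,\infty)$, and is the identity on $[c+2,\infty)$. Choose a compactly supported function $\rho$ on $\bC^n$ equal to $1$ near $\{\psi\le c+2\}$. For small $\epsilon>0$, the function $\tilde\psi=\theta(\psi)+\epsilon\rho|z|^2$ is strictly plurisubharmonic and equals $\psi$ near $\cY$. It defines a positively curved metric on $\cO_\cX(\cY)$.

(3) Take the K\"ahler form $\ddb e^{\tilde\psi}$. Identify the punctured cone $\cL^{-1}\setminus0$ with $\cL\setminus0$ by inversion, and give it the cone metric $\ddb\|v\|^{-2}$, $v\in\cL$. Let $\Phi$ be the normal exponential map of $\cY$ for a Hermitian metric on $\cX$. In a chart with coordinates $(y,w)$ and $\cY=\{w=0\}$, we have $\Phi(y,v)=(y+O(|v|),\,v+O(|v|^2))$. Conjugating $\Phi$ by the dilation $(y,v)\mapsto(y,\tau v)$ therefore gives a map that is $O(\tau)$-close to the identity on $\{1\le|v|\le2\}$, with all derivatives. Hence the rescaled complex structure and the rescaled potential $\tau^2\|s\|^{-2}$ are $O(\tau)$-close to those of the cone. Since $\tau$ is comparable to $\fkr^{-1}$, this is the estimate in Definition \ref{def-AC}.
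\end{proof}

\subsection{Twisted sectors and quantum cohomology}\label{sec-QH}

Let $o\in\cC$ be a Gorenstein isolated Fano cone singularity on which $\bC^*$ acts effectively. The canonical module of $R$ is generated by a homogeneous form $\Omega$. Its weight $r$ is the log discrepancy of the divisor defined by the grading, so $r\in\bZ_{>0}$, and $K_\cY=\cL^{-r}$. We write $x=c_1(\cL)$.

Let $z\in\cC^\circ$ have stabilizer $\mu_\ell$. The \emph{weights} of $z$ are the integers $a_1,\dots,a_n\in\{1,\dots,\ell\}$ such that $\zeta\in\mu_\ell$ acts on $T_z\cC$ with eigenvalues $\zeta^{a_i}$. We let $a_1=\ell$ correspond to the direction of the orbit. A neighbourhood of the orbit has the form
\begin{equation}\label{eq-slice}
(\bC^*\times S)/\mu_\ell,\qquad \zeta\cdot(t,y_2,\dots,y_n)=(\zeta^{-1}t,\zeta^{a_2}y_2,\dots,\zeta^{a_n}y_n),
\end{equation}
where $S$ is a slice with coordinates $y_i$ centred at $z$, and $(t,y)$ corresponds to $t\cdot y$.

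For a root of unity $\zeta$, let $\cY^\zeta\subset\cY$ be the quotient of the fixed locus of $\zeta$ in $\cC^\circ$. As a suborbifold it depends only on the order of $\zeta$. The $\cY^\zeta$ are the twisted sectors of $\cY$, and only finitely many are nonempty. For $\lambda\in\bQ$ put $\cY_\lambda=\cY^{\exp(-2\pi\sqrt{-1}\lambda)}$. On $\cY_\lambda$ we have the locally constant functions
\begin{equation}\label{eq-iota}
\age_\lambda=\sum_{i=1}^n\{-\lambda a_i\},\qquad \iota_\lambda=r\lambda+\age_\lambda ,
\end{equation}
where $\{\cdot\}$ is the fractional part. The function $\iota_\lambda$ takes integer values, because $r\equiv\sum a_i\pmod\ell$ and $\lambda\ell\in\bZ$. On a connected component $Z$ of $\cY_\lambda$,
\begin{equation}\label{eq-dual}
\iota_\lambda+\iota_{-\lambda}=\age_\lambda+\age_{-\lambda}=n-1-\dim Z .
\end{equation}

The following is one half of the formula for the minimal discrepancy in \cite[\S2.2]{LZ24}.

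\begin{lem}\label{lem-iota}
If $\lambda>0$, then $\iota_\lambda\ge\md(o,\cC)+1$ on $\cY_\lambda$.
\end{lem}

\begin{proof}
The toric chart $(\bC\times S)/\mu_\ell$ extending \eqref{eq-slice} lies in a birational model of $\cC$, and $\{t=0\}$ maps to $o$. In this chart $\Omega$ is a unit times $t^{r-1}dt\wedge dy_2\wedge\dots\wedge dy_n$. The vector $(\lambda,\{-\lambda a_2\},\dots,\{-\lambda a_n\})$ belongs to the lattice $\bZ^n+\bZ\frac1\ell(1,-a_2,\dots,-a_n)$ of the chart. It is therefore $c$ times a primitive vector for some integer $c\ge1$. The corresponding toric divisor has centre $o$ and log discrepancy $\iota_\lambda/c$.
\end{proof}

We use genus zero orbifold Gromov--Witten theory \cite{AV02,CR02,AGV08}; a summary can be found in \cite[\S2]{CCLT09}. The \emph{degree} of a twisted stable map $f$ is $\deg f^*\cL\in\bQ$. We write $\la\cdots\ra_\delta$ for the sum of the invariants over all curve classes of degree $\delta$. The orbifold Poincar\'e pairing pairs $H^*(\cY_\lambda)$ with $H^*(\cY_{-\lambda})$, and the small quantum product is defined by
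\[
(\alpha*\beta,\gamma)=\sum_{\delta\ge0}\la\alpha,\beta,\gamma\ra_\delta\,q^\delta .
\]
The normalizations in the literature differ by positive factors, which will not matter. We need the following standard properties.

\begin{itemize}
\item[(Q1)] The stack of genus zero twisted stable maps of degree $\delta$ with markings in $\cY_{\lambda_1},\dots,\cY_{\lambda_k}$ is proper, and it is quasi-finite over the stack of stable maps to $Y$. It has a perfect obstruction theory of virtual dimension $r\delta+n-4+k-\sum_j\age_{\lambda_j}$.
\item[(Q2)] This stack is empty unless $\delta+\sum_j\lambda_j\in\bZ$. This follows from Riemann--Roch for $f^*\cL$ \cite[Theorem 7.2.1]{AGV08}.
\item[(Q3)] On classes of even topological degree the product is commutative and associative, with unit $1\in H^0(\cY_0)$. It is graded if $H^{2j}(\cY_\lambda)$ has degree $j+\age_\lambda$ and $q$ has degree $r$. In particular, the sum defining it is finite.
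\item[(Q4)] $\la x,\alpha,\beta\ra_\delta=\delta\la\alpha,\beta\ra_\delta$ for $\delta>0$.
\end{itemize}

By (Q2), the coefficient of $q^\delta$ in a product of classes on $\cY_\lambda$ and $\cY_{\lambda'}$ is a class on $\cY_{\lambda+\lambda'+\delta}$. Hence
\[
\cA=\bigoplus_{\lambda\in\bQ}H^{\mathrm{even}}(\cY_\lambda)\,q^\lambda
\]
is a ring. It is $\bZ$-graded: for a component $Z$ of $\cY_\lambda$, the summand $H^{2j}(Z)q^\lambda$ has degree $j+\iota_\lambda(Z)$. We write $\cA^j$ for the part of degree $j$.

\begin{exmp}\label{ex}
For $\cC=\bC^n$ with weights $w_1,\dots,w_n$ we have $r=\sum w_i$ and $\iota_\lambda=\sum\lceil\lambda w_i\rceil$. It follows from \cite{CCLT09} that $\cA=\bQ[x^{\pm1}]$, and this is the model for Proposition \ref{prop-ring}. On the other hand, the singular cone $z_0z_1+z_2^2+\dots+z_n^2=0$ with weights $(1,2k-1,k,\dots,k)$ has $r=(n-1)k$. So no lower bound on $r$ implies smoothness.
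\end{exmp}

\section{Proof of main results}

In \S\S\ref{sec-curves}--\ref{sec-Hilb} we keep the setting of \S\ref{sec-QH} and assume that $\md(o,\cC)\ge n-1$. By Lemma \ref{lem-iota},
\begin{equation}\label{eq-hyp}
\iota_\lambda\ge n\quad\text{on }\cY_\lambda\text{ for all }\lambda>0 .
\end{equation}
Our goal is to show that $R$ is a polynomial ring.

\subsection{Orbifold rational curves of minimal degree}\label{sec-curves}

Let $\bP(1,m)$ have coordinates $(u,v)$ of weights $(1,m)$, and put $\infty=\{u=0\}$. A \emph{teardrop} in $\cY$ is a nonconstant representable morphism $f:\bP(1,m)\to\cY$ for some $m\ge1$. If $f^*\cL=\cO(k)$, then $f$ is induced by a morphism
\begin{equation}\label{eq-F}
F:\bC^2\setminus0\to\cC^\circ,\qquad F(tu,t^mv)=t^k\cdot F(u,v).
\end{equation}
Its degree is $k/m$, and representability means that $\gcd(k,m)=1$.

\begin{prop}[{\cite[Proposition 2.6]{LZ25}}]\label{prop-exist}
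The orbifold $\cY$ contains a teardrop.
\end{prop}

The proof is recalled in Appendix \ref{app}. Degrees of teardrops have bounded denominators, so there is a teardrop of minimal degree $\delta$. By (Q2), its point $\infty$ maps to a component $Z$ of the sector $\cY_{-\delta}$. Let $\cM$ be the stack of genus zero twisted stable maps of degree $\delta$ with two markings, the first untwisted and the second in $Z$. By (Q1) and \eqref{eq-dual},
\begin{equation}\label{eq-vdim}
\mathrm{vdim}\,\cM=\iota_\delta(Z)+\dim Z-1 .
\end{equation}
Writing $Z$ also for its coarse space, we have the evaluation map $\ev:\cM\to Y\times Z$. Let $\cM^\circ$ be the open substack on which the two markings have different images in $Y$. It is nonempty. The next lemma is the bend-and-break step of \cite{LZ25}, in the form that we need. It does not use \eqref{eq-hyp}.

\begin{lem}\label{lem-bb}
Every map in $\cM^\circ$ is a teardrop, and $\ev$ has finite fibres on $\cM^\circ$. In particular, $\iota_\delta(Z)\le n$.
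\end{lem}

\begin{proof}
Suppose that a map in $\cM^\circ$ has a reducible domain. Its dual graph is a tree with at least two leaves. By stability a contracted leaf would carry both markings, which is excluded on $\cM^\circ$. So all leaves have positive degree. One of them does not carry the second marking, and its only possible orbifold point is its node. This leaf is a teardrop of degree less than $\delta$, a contradiction.

The fibres of $\ev$ are proper. Suppose that one in $\cM^\circ$ has positive dimension. By (Q1) we obtain a family of stable maps to $Y$ over a smooth complete curve $B$ that is not constant in moduli. It consists of a $\bP^1$-bundle $\Sigma\to B$, two disjoint sections, and a morphism $g:\Sigma\to Y$ that contracts each section to a point. The preimage of an ample divisor missing these two points is a multisection disjoint from both sections. After a finite base change we thus have three disjoint sections, so $\Sigma=\bP^1\times B$ and $g$ contracts $\{0\}\times B$. Then $g$ factors through $\bP^1$ and the family is constant, a contradiction.

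Finally, $\mathrm{vdim}\,\cM\le\dim\cM^\circ\le n-1+\dim Z$, so \eqref{eq-vdim} gives $\iota_\delta(Z)\le n$.
\end{proof}

As in the argument of Koll\'ar and Ruan for uniruled manifolds (see \cite{Rua99}), minimal curves give a nonzero invariant. Let $\pt_\cY$ and $\pt_Z$ be top degree classes with positive integral on $\cY_0$ and on $Z\subset\cY_{-\delta}$.

\begin{prop}\label{prop-GW}
We have $\iota_\delta(Z)=n$, the map $\ev$ is surjective, and $\la\pt_\cY,\pt_Z\ra_\delta>0$.
\end{prop}

\begin{proof}
Lemma \ref{lem-bb} and \eqref{eq-hyp} give $\iota_\delta(Z)=n$. Hence $\cM^\circ$ has pure dimension $\mathrm{vdim}\,\cM=\dim(Y\times Z)$, and each of its components dominates the irreducible variety $Y\times Z$. Since $\ev$ is proper, it is surjective. Write $\ev_*[\cM]^{\mathrm{vir}}=c\,[Y\times Z]$. The number $c$ can be computed over the complement of the diagonal. There the moduli stack has the expected dimension, so its virtual class is its fundamental class. Thus $c>0$, and the invariant is a positive multiple of $c$.
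\end{proof}

\subsection{The quantum cohomology ring}

Put $b_\lambda=\dim H^{\mathrm{even}}(\cY_\lambda)$.

\begin{prop}\label{prop-ring}
We have $\cA=\bQ[x^{\pm1}]$. For every $\lambda>0$ with $\cY_\lambda\neq\emptyset$,
\begin{equation}\label{eq-min}
\min_{\cY_\lambda}\iota_\lambda=\sum_{0\le\kappa<\lambda}b_\kappa .
\end{equation}
In particular, $r=\sum_{0\le\kappa<1}b_\kappa$.
\end{prop}

\begin{proof}
By \eqref{eq-hyp}, the summands of $\cA$ with $\lambda>0$ have degree at least $n$. If $\lambda<0$ and $Z'$ is a component of $\cY_\lambda$, then by \eqref{eq-dual} the degrees in $H^{\mathrm{even}}(Z')q^\lambda$ are at most
\[
\dim Z'+\iota_\lambda=n-1-\iota_{-\lambda}\le-1 .
\]
Therefore $\cA^0=\bQ\cdot1$.

Since $\iota_\delta(Z)=n$, the element $\alpha=\pt_Z\,q^{-\delta}$ has degree $-1$. So $x*\alpha=c\cdot1$ for some $c\in\bQ$. Pairing with $\pt_\cY$ and using (Q4), we get
\[
c\,(1,\pt_\cY)=\la x,\pt_Z,\pt_\cY\ra_\delta=\delta\la\pt_Z,\pt_\cY\ra_\delta>0 .
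\]
Thus $x$ is invertible. By associativity, multiplication by $x$ is a bijection $\cA^j\to\cA^{j+1}$. Hence each $\cA^j$ is one-dimensional, spanned by the $j$-th quantum power of $x$.

The grading is compatible with the decomposition by $\lambda$, so $\cA^j$ lies in a single summand $H^{\mathrm{even}}(\cY_{\lambda_j})q^{\lambda_j}$. Multiplication by $x$ does not lower the exponent of $q$, so the sequence $\lambda_j$ is nondecreasing. It takes each value $\kappa$ exactly $b_\kappa$ times, and $\lambda_{-1}<0=\lambda_0$. Both sides of \eqref{eq-min} are therefore equal to the least $j$ with $\lambda_j=\lambda$. The last assertion is the case $\lambda=1$.
\end{proof}

\subsection{The Hilbert series}\label{sec-Hilb}

Put $d(\zeta)=\dim\cY^\zeta+1$ if $\cY^\zeta\ne\emptyset$, and $d(\zeta)=0$ otherwise. We also write $d_\lambda=d(\exp(-2\pi\sqrt{-1}\lambda))$. Define
\[
H(t)=\sum_{k\ge0}(\dim R_k)\,t^k,\qquad \Psi(t)=\prod_\zeta(1-t/\zeta)^{d(\zeta)} .
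\]
Kawasaki's Riemann--Roch theorem \cite{Kaw79} states that, for all $k\in\bZ$,
\begin{equation}\label{eq-RR}
\chi(\cY,\cL^k)=\sum_\zeta\zeta^{-k}\int_{\cY^\zeta}\frac{e^{kx}\,\mathrm{Td}(\cY^\zeta)}{\prod_{i:\,\zeta^{a_i}\neq1}(1-\zeta^{a_i}e^{-\nu_i})},
\end{equation}
where the $\nu_i$ are the Chern roots of the eigenbundles of the normal bundle of $\cY^\zeta$.

\begin{prop}\label{prop-Psi}
We have $H=1/\Psi$ and $\deg\Psi=r$. Every nonempty $\cY_\lambda$ is connected, and for $\lambda>0$ we have on it
\begin{equation}\label{eq-sum}
\iota_\lambda=\sum_{0\le\kappa<\lambda}d_\kappa .
\end{equation}
\end{prop}

\begin{proof}
On a component $Z'$ of $\cY_\lambda$, the classes $1,x,\dots,x^{\dim Z'}$ are nonzero. So $d_\lambda\le b_\lambda$, and equality forces $\cY_\lambda$ to be connected or empty. By Proposition \ref{prop-ring}, the degree $D=\sum_{0\le\kappa<1}d_\kappa$ of $\Psi=\sum_j\Psi_jt^j$ is at most $r$.

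The coefficient of $\zeta^{-k}$ in \eqref{eq-RR} is a polynomial in $k$ of degree less than $d(\zeta)$. Hence
\[
\sum_{j=0}^D\Psi_j\,\chi(\cY,\cL^{k-j})=0\qquad\text{for all }k\in\bZ .
\]
By Kodaira vanishing for orbifolds \cite{Bai57}, $\chi(\cY,\cL^k)=\dim R_k$ for $k>-r$, where $R_k=0$ for $k<0$. So the coefficient of $t^k$ in $\Psi H$ vanishes whenever $k>D-r$. The constant term of $\Psi H$ is $1$. It follows that $D=r$ and $\Psi H=1$. The equality $D=r$ gives $d_\lambda=b_\lambda$ for all $\lambda$. This proves connectedness and turns \eqref{eq-min} into \eqref{eq-sum}.
\end{proof}

It is not yet clear that $\Psi$ is a product of factors $1-t^w$. To prove this we use a lemma of the same kind as Franz's independence lemma \cite{Fra35} and the terminal lemma \cite{MS84}, both of which also rest on Dirichlet's theorem that $L(1,\chi)\neq0$.

\begin{lem}\label{lem-L}
Let $\varphi:\bZ/\ell\to\bC$ be a function such that
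\begin{equation}\label{eq-zero}
\sum_{w:\,\zeta^w=1}\varphi(w)=0\qquad\text{for every }\zeta\in\mu_\ell .
\end{equation}
Using the principal branch of the logarithm, put $G(\zeta)=\sum_{w:\,\zeta^w\ne1}\varphi(w)\log(1-\zeta^w)$ for $\zeta\in\mu_\ell$. If $G(\zeta)$ depends only on the order of $\zeta$, then $\varphi=0$.
\end{lem}

\begin{proof}
Let $V$ be the space of functions $\mu_\ell\to\bC$, and define $(T_jh)(\zeta)=h(\zeta^j)$ for $h\in V$. Then $T_iT_j=T_{ij}$, and each $T_j$ has norm at most $1$ for the supremum norm. Put $\hat\varphi(\zeta)=\sum_w\varphi(w)\zeta^w$. By \eqref{eq-zero} we have $\hat\varphi(\zeta^j)=\sum_{\zeta^w\neq1}\varphi(w)\zeta^{jw}$. Abel's theorem for Dirichlet series gives
\[
-G=\lim_{s\to1^+}\sum_{j\ge1}j^{-s}\,T_j\hat\varphi .
\]
Decompose $V=\bigoplus V_\chi$ over the Dirichlet characters modulo $\ell$, where $T_j$ acts on $V_\chi$ by $\chi(j)$ for $j$ prime to $\ell$. All the $T_j$ preserve this decomposition. For $s>1$ we have on $V_\chi$
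\[
\sum_{j\ge1}j^{-s}T_j=L(s,\chi)\prod_{p\mid\ell}(1-p^{-s}T_p)^{-1}.
\]
If $\chi$ is nontrivial, this converges to an invertible operator as $s\to1^+$. By assumption $G$ has no component in such a $V_\chi$, so neither has $\hat\varphi$. Thus $\hat\varphi$, and hence $\varphi$, is invariant under $(\bZ/\ell)^\times$. In other words, $\varphi(w)$ depends only on $\gcd(w,\ell)$. Condition \eqref{eq-zero} says that $\sum_{m\mid w}\varphi(w)=0$ for each divisor $m$ of $\ell$. Downward induction on $m$ now gives $\varphi(m)=0$.
\end{proof}

From now on, fix a point $z\in\cC^\circ$ whose stabilizer $\mu_\ell$ has \emph{maximal} order. Let $a_1=\ell,a_2,\dots,a_n$ be its weights.

\begin{prop}\label{prop-Hilb}
$H(t)=\prod_{i=1}^n(1-t^{a_i})^{-1}$.
\end{prop}

\begin{proof}
The number $d(\zeta)$ depends only on the order of $\zeta$, and it vanishes if that order exceeds $\ell$. By downward induction there are unique integers $e(1),\dots,e(\ell)$, a priori of either sign, such that
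\[
d(\zeta)=\sum_{w:\,\zeta^w=1}e(w)\qquad\text{for all roots of unity }\zeta .
\]
Then $\Psi=\prod_w(1-t^w)^{e(w)}$ and $r=\sum_we(w)\,w$. Put $\varphi(w)=e(w)-\#\{i:a_i=w\}$, and regard $\varphi$ as a function on $\bZ/\ell=\{1,\dots,\ell\}$. We must show that $\varphi=0$, so we check the hypotheses of Lemma \ref{lem-L}.

Let $\zeta=\exp(-2\pi\sqrt{-1}\lambda)\in\mu_\ell$ with $\lambda>0$. The sector $\cY^\zeta$ is connected and contains the image of $z$. Its dimension, its age and its normal eigenvalues can therefore be read off at $z$.

\emph{Dimension.} We have $d(\zeta)=\#\{i:\zeta^{a_i}=1\}$. This is \eqref{eq-zero}. Comparing it with the case $\zeta=1$ also gives $\sum_{\zeta^w\ne1}\varphi(w)=0$.

\emph{Age.} The interval $[0,\lambda)$ contains $\lceil\lambda w\rceil$ multiples of $1/w$. So \eqref{eq-sum} gives
\[
\iota_\lambda=\sum_we(w)\lceil\lambda w\rceil=r\lambda+\sum_we(w)\{-\lambda w\}.
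\]
By \eqref{eq-iota} this means that $\sum_w\varphi(w)\{-\lambda w\}=0$. For $\zeta^w\ne1$, the imaginary part of $\log(1-\zeta^w)$ is $\pi(\{-\lambda w\}-\frac12)$. Hence $\mathrm{Im}\,G(\zeta)=0$.

\emph{Normal eigenvalues.} We compute $\lim_{t\to\zeta}(1-t/\zeta)^{d(\zeta)}H(t)$ once from \eqref{eq-RR} and once from $H=1/\Psi$. The result is
\[
\prod_{\zeta^{a_i}\ne1}(1-\zeta^{a_i})^{-1}\int_{\cY^\zeta}x^{d(\zeta)-1}
=\prod_{\zeta^w=1}w^{-e(w)}\prod_{\zeta^w\neq1}(1-\zeta^w)^{-e(w)} .
\]
Taking logarithms of absolute values,
\[
\mathrm{Re}\,G(\zeta)=-\log\int_{\cY^\zeta}x^{d(\zeta)-1}-\sum_{\zeta^w=1}e(w)\log w .
\]
The right-hand side depends only on the order of $\zeta$. Lemma \ref{lem-L} now gives $\varphi=0$.
\end{proof}

\begin{prop}\label{prop-poly}
$R$ is a polynomial ring on homogeneous generators of degrees $a_1,\dots,a_n$.
\end{prop}

\begin{proof}
We have $\iota_\delta=n=d_0$. By \eqref{eq-sum}, $\delta$ is then the least positive $\lambda$ with $\cY_\lambda\neq\emptyset$, that is, $\delta=1/\ell$. As $\cY_{-\delta}$ is connected, $Z$ contains the image $[z]$ of $z$. By Proposition \ref{prop-GW} and Lemma \ref{lem-bb}, every point of $Y\setminus[z]$ lies on a teardrop of degree $1/\ell$ that sends $\infty$ to $[z]$. In the notation of \eqref{eq-F}, $\cC^\circ$ is therefore covered by the images of morphisms $F$ with
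\begin{equation}\label{eq-F1}
F(tu,t^\ell v)=t\cdot F(u,v),\qquad F(0,1)=z .
\end{equation}

On the neighbourhood \eqref{eq-slice} consider the functions $X_1=t^\ell$ and $X_i=t^{a_i}y_i$ for $i\ge2$. They are homogeneous of degrees $a_1,\dots,a_n$, and they are coordinates near $z=(1,0,\dots,0)$. A nonzero $f\in R_k$ has an expansion
\[
f=\sum_Ic_I\,X_1^{(k-|I|)/\ell}X_2^{i_2}\cdots X_n^{i_n},\qquad |I|=a_2i_2+\dots+a_ni_n\equiv k\pmod\ell .
\]
Let $\nu(f)$ be the least $|I|$ with $c_I\ne0$, and let $\mathrm{in}(f)$ be the sum of the terms with $|I|=\nu(f)$.

We claim that $\nu(f)\le k$. Choose $F$ as in \eqref{eq-F1} with $f\circ F\not\equiv0$. For $i\ge2$, the germ $h_i(u)=X_i(F(u,1))$ vanishes at $0$ and satisfies $h_i(\zeta u)=\zeta^{a_i}h_i(u)$ for $\zeta\in\mu_\ell$. Since $1\le a_i\le\ell$, this gives $h_i(u)=O(u^{a_i})$. The germ $X_1(F(u,1))$ is a unit. Hence $f(F(u,1))=O(u^{\nu(f)})$. On the other hand, $f\circ F$ is a nonzero weighted homogeneous polynomial of degree $k$, so $f(F(u,1))$ is a nonzero polynomial of degree at most $k$. This proves the claim.

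By the claim, $\mathrm{in}(f)$ lies in the degree $k$ part $P_k$ of the polynomial ring $P=\bC[X_1,\dots,X_n]$. Initial forms thus define an injective linear map $\mathrm{gr}_\nu R_k\to P_k$ that preserves the grading by $|I|$. By Proposition \ref{prop-Hilb} the two spaces have the same dimension, so the map is bijective. Choose $f_i\in R_{a_i}$ with $\mathrm{in}(f_i)=X_i$. Initial forms are multiplicative, so the $f_i$ are algebraically independent. The subring $\bC[f_1,\dots,f_n]$ has the same Hilbert series as $R$, and hence equals $R$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm-md}]
After rescaling the grading we may assume that the action is effective. If $\cC$ is Gorenstein, discrepancies are integers. Then $\md(o,\cC)\ge n-1$ and Proposition \ref{prop-poly} applies.

Suppose that $K_\cC$ has Cartier index $m>1$. Form the index one cover $\tilde\cC=\Spec\bigoplus_{j=0}^{m-1}\omega_R^{[j]}$ using a homogeneous generator of $\omega_R^{[m]}$. Shift the degrees of the summands by suitable rational numbers and clear denominators. The coordinate ring of $\tilde\cC$ then becomes a graded normal domain that is finite over $R$. The cover is \'etale over $\cC^\circ$, so $\tilde\cC$ is a Gorenstein cone. Each log discrepancy over its vertex is a positive integer multiple of a log discrepancy over $o$ \cite[proof of Proposition 5.20]{KM98}. By the first case, $\tilde\cC$ is smooth.

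Thus $o\in\cC$ is locally the quotient of $\bC^n$ by a linear action of $\mu_m$ that is free away from $0$. The ages of a generator and of its inverse add up to $n$. As in Lemma \ref{lem-iota}, each of them is at least $\md(o,\cC)+1$. So $\md(o,\cC)\le n/2-1\le n-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-AC}]
By Theorems \ref{thm-LZ} and \ref{thm-md}, the vertex of the asymptotic cone is smooth. Lemma \ref{lem-vol} gives (1).

Let $g$ be an AC Ricci-flat K\"ahler metric on $\bC^n$. Its asymptotic cone is Ricci-flat, so it is Euclidean by Lemma \ref{lem-vol}. The asymptotic volume ratio of $g$ is then $1$, and the Bishop--Gromov theorem shows that $(\bC^n,g)$ is isometric to $\bR^{2n}$. Since the complex structure is parallel, the isometry can be chosen holomorphic.

Finally, Sun and Zhang \cite{SZ23} proved that a complete Calabi--Yau manifold with Euclidean volume growth and quadratic curvature decay is AC. A Ricci-flat K\"ahler metric on the simply connected manifold $\bC^n$ has a parallel holomorphic volume form, so their theorem applies. This proves (2).
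\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-compact} and Theorems \ref{thm-LZ} and \ref{thm-md}, the ring $\bigoplus_kH^0(\cY,\cL^k)$ is a polynomial ring on homogeneous generators $f_1,\dots,f_n$. Let $w_i$ be their degrees. Then $(\cY,\cL)=(\bP(w_1,\dots,w_n),\cO(1))$, and $H^1(\cY,\cL^k)=0$ for $k\ge0$.

The orbifold $\cX$ is projective and $H^1(X)=0$, so $H^1(\cX,\cO_\cX)=0$. The exact sequences
\[
0\to\cO_\cX((k-1)\cY)\xrightarrow{\ s\ }\cO_\cX(k\cY)\to\cL^k\to0
\]
show inductively that $H^1(\cX,\cO_\cX(k\cY))=0$ for $k\ge0$. Each $f_i$ therefore extends to a section $s_i$ of $\cO_\cX(w_i\cY)$. By induction on the degree, $s,s_1,\dots,s_n$ generate the section ring of $\cO_\cX(\cY)$. This ring has dimension $n+1$, so it is a polynomial ring. By Proposition \ref{prop-compact}(1) and (2), $\cX$ is recovered from its section ring as in \S\ref{sec-cones}. Hence $\cX=\bP(1,w_1,\dots,w_n)$ and $\cY=\{s=0\}$.
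\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-contact}]
Represent the singularity by a cone $\cC$. Its link is a sphere, so $\cC$ is numerically $\bQ$-Gorenstein \cite[Lemma 3.3]{McL16}. For such singularities whose link has $b_1=0$, \cite[Theorem 1.1]{McL16} shows that the contact structure of the link determines whether the minimal discrepancy is nonnegative, and determines its value if it is. Comparison with a smooth point gives $\md(o,\cC)=n-1$. By \cite[Corollary 5.17]{BdFFU}, $\cC$ is then $\bQ$-Gorenstein and klt, so Theorem \ref{thm-md} applies. The second assertion follows from Lemma \ref{lem-vol}, applied to the K\"ahler cone over the Sasaki--Einstein manifold.
\end{proof}

\appendix
\section{A proof of Proposition \ref{prop-exist}}\label{app}

The argument is Mori's, as adapted to orbifolds in \cite{CT09,LZ25}. Spread out $(\cY,\cL)$ over a finitely generated subring $\Lambda\subset\bC$ in which the orders of all stabilizers are invertible. We may assume that every geometric fibre is a smooth proper tame Deligne--Mumford stack on which $\cL$ is ample and $K=\cL^{-r}$. Teardrops of degree at most $n/r$ form a stack of finite type over $\Lambda$. By Chevalley's theorem, it suffices to find one in the geometric fibre $\cY'$ over each closed point.

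The properness, quasi-finiteness and dimension estimate in (Q1) hold for tame stacks, so Lemma \ref{lem-bb} is valid for $\cY'$. It shows that a teardrop of minimal degree $\delta$ satisfies $r\delta\le\iota_\delta(Z)\le n$. It is thus enough to find a teardrop of any degree in $\cY'$.

Choose a nonconstant morphism $f:B\to\cY'$ from a smooth projective curve of genus $g$, and a point $b\in B$. Composing with a power of Frobenius increases the degree of $f$ without changing $g$. So we may assume that
\[
\chi\bigl(B,f^*T_{\cY'}(-b)\bigr)=r\deg f^*\cL-(n-1)g>0 .
\]
Then $f$ moves in a nonconstant family over a curve, with the image of $b$ fixed. The graphs are twisted stable maps to $B\times\cY'$ with one untwisted marking. By properness \cite[Theorem 1.4.1]{AV02}, after a finite base change the family extends over a complete curve $T$.

If all the domains were irreducible, we would obtain a morphism $B\times T\to Y'$ that contracts $\{b\}\times T$. It would factor through $B$, and the family would be constant. So some domain is a copy of $B$ with trees of rational curves attached. A leaf of such a tree has at most two special points and is contracted in $B$, so by stability it is not contracted in $\cY'$. Its only possible orbifold point is its node. It is therefore a teardrop. \qed

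\begin{thebibliography}{BdFFU}

\bibitem[AGV08]{AGV08} D. Abramovich, T. Graber and A. Vistoli. Gromov--Witten theory of Deligne--Mumford stacks. \emph{Amer. J. Math.}, 130:1337--1398, 2008.

\bibitem[AV02]{AV02} D. Abramovich and A. Vistoli. Compactifying the space of stable maps. \emph{J. Amer. Math. Soc.}, 15:27--75, 2002.

\bibitem[Bai57]{Bai57} W. L. Baily. On the imbedding of $V$-manifolds in projective space. \emph{Amer. J. Math.}, 79:403--430, 1957.

\bibitem[BdFFU]{BdFFU} S. Boucksom, T. de Fernex, C. Favre and S. Urbinati. Valuation spaces and multiplier ideals on singular varieties. In \emph{Recent advances in algebraic geometry}, pages 29--51. Cambridge Univ. Press, 2014.

\bibitem[BM78]{BM78} L. Brenton and J. Morrow. Compactifications of $\bC^n$. \emph{Trans. Amer. Math. Soc.}, 246:139--153, 1978.

\bibitem[CCLT09]{CCLT09} T. Coates, A. Corti, Y.-P. Lee and H.-H. Tseng. The quantum orbifold cohomology of weighted projective spaces. \emph{Acta Math.}, 202:139--193, 2009.

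\bibitem[CoR21]{CoR21} R. J. Conlon and F. Rochon. New examples of complete Calabi--Yau metrics on $\bC^n$ for $n\ge3$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 54:259--303, 2021.

\bibitem[CR02]{CR02} W. Chen and Y. Ruan. Orbifold Gromov--Witten theory. \emph{Contemp. Math.}, 310:25--85, 2002.

\bibitem[CT09]{CT09} J.-C. Chen and H.-H. Tseng. Cone theorem via Deligne--Mumford stacks. \emph{Math. Ann.}, 345, 2009.

\bibitem[Fra35]{Fra35} W. Franz. \"Uber die Torsion einer \"Uberdeckung. \emph{J. Reine Angew. Math.}, 173:245--254, 1935.

\bibitem[GS26]{GS26} E. Gathercole and B. Simeonov. On the symplectic cohomology of orbifold divisor complements. arXiv:2611.14449, 2026.

\bibitem[Hir54]{Hir54} F. Hirzebruch. Some problems on differentiable and complex manifolds. \emph{Ann. of Math.}, 60:213--236, 1954.

\bibitem[Kaw79]{Kaw79} T. Kawasaki. The Riemann--Roch theorem for complex $V$-manifolds. \emph{Osaka J. Math.}, 16:151--159, 1979.

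\bibitem[Kaw93]{Kaw93} Y. Kawamata. The minimal discrepancy of a 3-fold terminal singularity. Appendix to V. V. Shokurov, 3-fold log flips. \emph{Russian Acad. Sci. Izv. Math.}, 40, 1993.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori. \emph{Birational geometry of algebraic varieties}. Cambridge Univ. Press, 1998.

\bibitem[KO73]{KO73} S. Kobayashi and T. Ochiai. Characterizations of complex projective spaces and hyperquadrics. \emph{J. Math. Kyoto Univ.}, 13:31--47, 1973.

\bibitem[Kol04]{Kol04} J. Koll\'ar. Seifert $G_m$-bundles. arXiv:math/0404386, 2004.

\bibitem[Lan26]{Lan26} A. Landi. Minimal log discrepancies are lower semicontinuous and bounded. arXiv:2611.30971, 2026.

\bibitem[Li19]{Li19} Y. Li. A new complete Calabi--Yau metric on $\bC^3$. \emph{Invent. Math.}, 217:1--34, 2019.

\bibitem[LP25]{LP25} P. Li and T. Peternell. Compactification of homology cells, Fujita's conjectures and the complex projective space. arXiv:2502.01072, 2025.

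\bibitem[LZ24]{LZ24} C. Li and Z. Zhou. K\"ahler compactification of $\bC^n$ and Reeb dynamics. arXiv, September 2024.

\bibitem[LZ25]{LZ25} C. Li and Z. Zhou. Minimal log discrepancy and orbifold curves. arXiv:2502.11847, 2025.

\bibitem[Mar96]{Mar96} D. Markushevich. Minimal discrepancy for a terminal cDV singularity is 1. \emph{J. Math. Sci. Univ. Tokyo}, 3:445--456, 1996.

\bibitem[McL16]{McL16} M. McLean. Reeb orbits and the minimal discrepancy of an isolated singularity. \emph{Invent. Math.}, 204:505--594, 2016.

\bibitem[MS84]{MS84} D. R. Morrison and G. Stevens. Terminal quotient singularities in dimensions three and four. \emph{Proc. Amer. Math. Soc.}, 90:15--20, 1984.

\bibitem[MSY08]{MSY08} D. Martelli, J. Sparks and S.-T. Yau. Sasaki--Einstein manifolds and volume minimisation. \emph{Comm. Math. Phys.}, 280:611--673, 2008.

\bibitem[Rua99]{Rua99} Y. Ruan. Virtual neighborhoods and pseudo-holomorphic curves. \emph{Turkish J. Math.}, 23:161--231, 1999.

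\bibitem[SZ23]{SZ23} S. Sun and J. Zhang. No semistability at infinity for Calabi--Yau metrics asymptotic to cones. \emph{Invent. Math.}, 233:461--494, 2023.

\bibitem[Sze19]{Sze19} G. Sz\'ekelyhidi. Degenerations of $\bC^n$ and Calabi--Yau metrics. \emph{Duke Math. J.}, 168:2651--2700, 2019.

\bibitem[Tia06]{Tia06} G. Tian. Aspects of metric geometry of four manifolds. In \emph{Inspired by S. S. Chern}, pages 381--397. World Scientific, 2006.

\bibitem[TY91]{TY91} G. Tian and S.-T. Yau. Complete K\"ahler manifolds with zero Ricci curvature II. \emph{Invent. Math.}, 106:27--60, 1991.

\bibitem[Wan26]{Wan26} H. Wang. Projective compactifications of hypersurface complements. arXiv:2610.38376, 2026.

\end{thebibliography}

\end{document}
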